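\documentclass{amsart}
\usepackage{mathtools, mathrsfs, amssymb, enumerate, hyperref}

\numberwithin{equation}{section}

\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cB{\mathscr{B}}
\newcommand\cO{\mathscr{O}}
\newcommand\cX{\mathscr{X}}
\newcommand\cY{\mathscr{Y}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\LL{\mathbb{L}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\fg{\mathfrak{g}}
\newcommand\GL{\mathrm{GL}}
\newcommand\CH{\mathrm{CH}}
\newcommand\Hnr{H^{3}_{\mathrm{nr}}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\Sq{\operatorname{Sq}^{1}}
\newcommand\kstack{\mathrm{K}_{0}(\mathrm{Stack}_{k})}
\newcommand\kvar{\mathrm{K}_{0}(\mathrm{Var}_{k})}
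\newcommand\kcomp{\widehat{\mathrm{K}}_{0}(\mathrm{Var}_{k})}

\begin{document}

\title{The motivic class of the classifying stack of $E_{8}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic $0$ the class of the classifying stack of $E_{8}$ in the Grothendieck ring of stacks is not the inverse of the class of the group. Thus the expected class formula fails for a split, simple and simply connected group.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$. An algebraic stack $\cX$ of finite type over $k$ with affine stabilizers defines an element $\{\cX\}$ of Ekedahl's Grothendieck ring $\kstack$ \cite{Ek1}. For an affine algebraic group $G$, the class $\{\cB G\}$ of the classifying stack is expected to reflect the birational geometry of the quotients of the representations of $G$.

For a finite group the expected value of $\{\cB G\}$ is $1$. Ekedahl showed that a non-zero unramified Brauer group prevents this \cite{Ek2}, and Scavia did the same for unramified cohomology of degree $3$ \cite{Sc2}.

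For a connected group the expected formula is
\[
\{\cB G\} = \{G\}^{-1}.
\]
It holds for special groups, such as $\mathrm{SL}_{n}$ and $\mathrm{Sp}_{2n}$. Under mild conditions on $k$, it was proved by Bergh for $\mathrm{PGL}_{2}$ and $\mathrm{PGL}_{3}$ \cite{Be}, by Dhillon and Young for $\mathrm{SO}_{n}$ with $n$ odd \cite{DY}, by Talpo and Vistoli for all split $\mathrm{SO}_{n}$ \cite{TV}, and by Pirisi and Talpo for $G_{2}$, $\mathrm{Spin}_{7}$ and $\mathrm{Spin}_{8}$ \cite{PT}. Talpo and Vistoli point out that no general reason for the formula is known. Scavia found a non-split torus for which it fails \cite{Sc1}, and Pirisi and Talpo proposed $\mathrm{Spin}_{n}$ with $n \geq 15$ as candidates for a split counterexample. We know of no published counterexample over an algebraically closed field.

In this paper we show that the formula fails even among simply connected simple groups.

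\begin{maintheorem}
Let $k$ be a field of characteristic $0$, and let $E_{8}$ be the split group of that type over $k$. Then
\[
\{\cB E_{8}\} \neq \{E_{8}\}^{-1},
\]
both in $\kstack$ and in the completed ring $\kcomp$.
\end{maintheorem}

The positive results above are obtained from explicit stratifications, which seem out of reach for $E_{8}$. The obstructions used for finite groups are not available either, because the unramified cohomology of $\cB E_{8}$ vanishes in degrees $2$ and $3$ (see \cite{Ga}). So we argue indirectly.

The failure of the integral Hodge conjecture defines a map $z$ from the Grothendieck ring of complex stacks to $\QQ(t)$, which vanishes on $\{E_{8}\}^{-1}$. The invariant used in \cite{Sc2} is the first term of the expansion of $z$ at infinity; we look at the poles of $z$ instead. The prime $31$ does not divide the order of the Weyl group of $E_{8}$. Using this, we show that at roots of unity of order divisible by $31$ the poles of $z(\cB E_{8})$ all come from one finite subgroup, of the form $2^{5+10} \rtimes \ZZ/31$ (Theorem~\ref{thm:main}). We also show that the group $2^{5+10}$ has non-zero unramified cohomology in degree $3$ (Proposition~\ref{prop:unramified}), and that this forces such a pole to exist (Proposition~\ref{prop:frobenius}).

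Several ingredients are borrowed. The map $z$ is a generating series for the $2$-primary part of Scavia's invariants \cite{Sc2}, and the induction on stabilizers goes back to \cite{Ek2}. The proof of Proposition~\ref{prop:frobenius} adapts arguments of Venkov and Quillen in group cohomology \cite{Qu}. The unramified class is of the kind studied by Peyre for odd primes \cite{Pe}.

\section{The Grothendieck ring of algebraic stacks}

Until Corollary~\ref{cor:main} we take $k = \CC$. Varieties need not be irreducible, and $\ell$ denotes the length of a finite abelian $2$-group.

The ring $\kstack$ is the localization of $\kvar$ at $\LL = \{\mathbb{A}^{1}\}$ and at the elements $\LL^{n} - 1$ \cite[Theorem~1.2]{Ek1}. It maps to the completion $\kcomp$ of $\kvar[\LL^{-1}]$ for the filtration by dimension. Passing to a vector bundle of rank $r$ multiplies the class by $\LL^{r}$, and $\{[X/\GL_{n}]\} = \{X\}\{\GL_{n}\}^{-1}$.

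For a smooth projective variety $X$, let $Z_{d}(X)$ be the $2$-primary torsion subgroup of the cokernel of $\CH_{d}(X) \to H_{2d}(X, \ZZ)$. By the Lefschetz theorem on divisors it vanishes unless $0 \leq d \leq \dim X - 2$. This defines an additive functor on Chow motives.

Bondarko, extending work of Gillet and Soul\'e, has constructed an exact weight complex functor from Voevodsky's category of geometric motives to the bounded homotopy category of Chow motives, which is the obvious embedding on Chow motives \cite{Bo, GS}. For any variety $X$, apply $Z_{d}$ to the weight complex of the motive with compact support $M^{c}(X)$, and call $Z_{i,d}(X)$ the $i$-th homology group. The standard properties of $M^{c}$ \cite{Vo} give the following.

\begin{enumerate}[(a)]
\item The $Z_{i,d}(X)$ are finite $2$-groups, almost all zero, and they vanish unless $0 \leq d \leq \dim X - 2$. If $X$ is smooth and projective, then $Z_{0,d}(X) = Z_{d}(X)$ and the others vanish.
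\item A closed subvariety and its complement give a long exact sequence. For an affine bundle $E \to X$ of rank $r$ we have $Z_{i,d+r}(E) = Z_{i,d}(X)$.
\item For $X$ smooth of pure dimension $n$, set $Z^{j}(X) = \bigoplus_{i} Z_{i,n-j}(X)$. Since $M^{c}(X)$ is a twist of the dual of $M(X)$, the group $Z^{*}(X)$ is contravariant for finite correspondences and is a graded module over $\CH^{*}(X)$. These structures preserve the index $i$. For a vector bundle $E$ of rank $r$, the sequence
\[
Z^{j-r}(X) \xrightarrow{\ c_{r}(E)\ } Z^{j}(X) \longrightarrow Z^{j}(E \smallsetminus 0)
\]
is exact.
\end{enumerate}

Set
\[
z(X) = \sum_{i,d} (-1)^{i}\,\ell\bigl(Z_{i,d}(X)\bigr)\,t^{d} \in \ZZ[t].
\]
By (b), this extends to an additive map $z\colon \kstack \to \QQ(t)$ such that $z(\LL x) = t\,z(x)$. Since $z(1) = 0$, it kills all rational functions of $\LL$. By (a), for a quotient stack $\cX$ the function $z(\cX)$ has degree at most $\dim\cX - 2$. The expansion of $z$ at infinity factors through $\kcomp$.

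For a finite group $H$ with a faithful representation $W$, write $\Hnr(H)$ for the unramified cohomology group $\Hnr(\CC(W)^{H}, \QQ_{2}/\ZZ_{2})$. It does not depend on $W$.

\begin{proposition}[cf.\ \cite{Sc2}]\label{prop:leading}
For a finite group $H$ we have $z(\cB H) = \ell\bigl(\Hnr(H)\bigr)t^{-2} + O(t^{-3})$ at infinity.
\end{proposition}

\begin{proof}
Let $n = \dim W$, and let $X$ be a smooth projective model of $W/H$. Then $t^{n}z(\cB H) - z(X)$ has degree at most $n - 3$. Since $X$ is unirational, $Z_{n-2}(X)$ is isomorphic to $\Hnr(\CC(X), \QQ_{2}/\ZZ_{2})$ by \cite[Th\'eor\`eme~1.1]{CV}.
\end{proof}

We call a finite group \emph{hypoelementary} if it has a normal $2$-subgroup with cyclic quotient of odd order. Let $\pi$ be a finite group, and let $H$ run over representatives of the conjugacy classes of its hypoelementary subgroups. Since the table of marks is triangular, there are rational numbers $a_{H}$ such that
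\begin{equation}\label{eq:marks}
\sum_{H} a_{H}\,\bigl|(\pi/H)^{P}\bigr| = 1 \quad\text{for every hypoelementary } P \subseteq \pi.
\end{equation}

\begin{proposition}\label{prop:conlon}
If $\cY \to \cX$ is a $\pi$-torsor over a quotient stack, then $z(\cX) = \sum_{H} a_{H}\,z(\cY/H)$.
\end{proposition}

\begin{proof}
Clearing denominators in \eqref{eq:marks} and moving the negative terms across, we get finite $\pi$-sets $\Sigma$ and $\Sigma'$ on which each hypoelementary subgroup has the same number of fixed points. We must show that $z(\cY \times^{\pi} \Sigma) = z(\cY \times^{\pi} \Sigma')$. After passing to a $\GL_{n}$-torsor and stratifying, we may assume that $\cX$ is a smooth connected variety.

By Conlon's theorem \cite[\S 81B]{CR}, the modules $\ZZ_{2}[\Sigma]$ and $\ZZ_{2}[\Sigma']$ are isomorphic. So there are equivariant maps between $\ZZ[\Sigma]$ and $\ZZ[\Sigma']$ whose two composites are multiplication by an odd integer. They induce finite correspondences between $\cY \times^{\pi} \Sigma$ and $\cY \times^{\pi} \Sigma'$ with the same property, hence isomorphisms of the $2$-groups $Z_{i,d}$.
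\end{proof}

Let $\cO \subseteq \QQ(t)$ be the ring of functions that have no pole at any root of unity of order divisible by $31$. The elements $t$ and $t^{n} - 1$, for $n$ prime to $31$, are units of $\cO$. The sign $\equiv$ will denote congruence modulo $\cO$.

\begin{proposition}\label{prop:finite}
Let a finite group $K$ act on a variety $Y$.
\begin{enumerate}[\upshape(1)]
\item The function $z([Y/K])$ has no pole at $0$.
\item Suppose that for every non-trivial subgroup $H$ that fixes a point of $Y$, the group $N_{K}(H)$ has an irreducible representation of dimension prime to $31$ which is non-trivial on $H$. Then $z([Y/K]) \in \cO$. In particular this holds when $|K|$ is prime to $31$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the largest order of a stabilizer. After stratifying, $Y = K \times^{M} Y_{0}$, where $M = N_{K}(H)$ and all the points of $Y_{0}$ have stabilizer $H$. If $H = 1$, then $z([Y/K])$ is a polynomial.

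Otherwise let $W$ be an irreducible representation of $M$ which is non-trivial on $H$, of dimension prime to $31$ in case (2). Then $W^{H} = 0$, so $Y' = K \times^{M} (Y_{0} \times (W \smallsetminus 0))$ has smaller stabilizers. We conclude from the equality $(t^{\dim W} - 1)\,z([Y/K]) = z([Y'/K])$.
\end{proof}

The next result is our source of poles.

\begin{proposition}\label{prop:frobenius}
Let $\Gamma = Q \rtimes C$, where $Q$ is a finite $2$-group and $C$ is a group of order $31$ that fixes no non-trivial element of $Q$. If $\ell(\Hnr(Q))$ is not divisible by $31$, then $z(\cB\Gamma) \notin \cO$.
\end{proposition}

\begin{proof}
Set $\Delta = 31\,z(\cB\Gamma) - z(\cB Q)$. By Proposition~\ref{prop:leading}, $\Delta$ vanishes at infinity, and its coefficient of $t^{-2}$ is not zero. So $\Delta$ has a pole. By Proposition~\ref{prop:finite} this pole is not at $0$, and $z(\cB Q) \in \cO$. It remains to show that every non-zero pole of $\Delta$ is a root of unity of order divisible by $31$.

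For a finite group $H$ acting on a smooth variety $Y$, set $Z^{j}([Y/H]) = Z^{j}((Y \times W^{\circ})/H)$. Here $W^{\circ}$ is an open subset of a representation on which $H$ acts freely, with complement of codimension larger than $j$. By (a) and (b) this is well defined, as for Chow groups \cite{To1}. The expansion of $z(\cB H)$ at infinity is the series whose coefficient of $t^{-j}$ is the length of $Z^{j}(\cB H)$, counted with the signs $(-1)^{i}$. By transfer, $Z^{*}(\cB\Gamma) = Z^{*}(\cB Q)^{C}$. Hence
\begin{equation}\label{eq:trace}
\Delta = \sum_{1 \neq c \in C}\ \sum_{j \geq 0} \operatorname{tr}\bigl(c \mid Z^{j}(\cB Q)\bigr)\,t^{-j},
\end{equation}
where $\operatorname{tr}$ is the sum of the Brauer characters of the composition factors, with the same signs.

We claim that $Z^{*}(\cB Q)$ is finitely generated over the ring generated by the Chern classes $c_{1}, \dots, c_{n}$ of a faithful representation of dimension $n$. Let $Y_{r}$ be the variety of $r$-frames in this representation. By (b) and (c), the quotient of $Z^{*}([Y_{r}/Q])$ by the multiples of $c_{n-r}$ embeds in $Z^{*}([Y_{r+1}/Q])$. Since $Y_{n}/Q$ is a variety, the claim follows by descending induction on $r$.

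In particular $Z^{*}(\cB Q)$ is killed by a power of $2$. Let $M$ be the graded module associated with its $2$-adic filtration, tensored with $\overline{\FF}_{2}$. It is finitely generated over the subalgebra $R \subseteq \CH^{*}(\cB Q) \otimes \overline{\FF}_{2}$ generated by all Chern classes, and $C$ acts compatibly on $R$ and $M$.

Fix a generator $c$ of $C$. Consider the span of the elements $c_{m}(W) - c_{m}(W^{c})$, where $W$ runs over the irreducible representations of $Q$. It is the image of $1 - c$ on a finite-dimensional graded representation of $C$. So it has a basis $x_{1}, \dots, x_{s}$ of homogeneous eigenvectors, of positive degrees $d_{1}, \dots, d_{s}$, with non-trivial eigenvalues.

Let us show that $R$ is finite over $\overline{\FF}_{2}[x_{1}, \dots, x_{s}]$. It is enough to check that a homomorphism $\varphi\colon R \to \overline{\FF}_{2}$ that kills the $x_{m}$ kills all elements of positive degree. By Yagita's theorem \cite[Chapter~8]{To2}, an element of $\CH^{*}(\cB Q)/2$ is nilpotent if it vanishes on all elementary abelian subgroups $E$. Also $\CH^{*}(\cB E) \otimes \overline{\FF}_{2} = \sym(\widehat{E} \otimes \overline{\FF}_{2})$ is finite over $R$. So $\varphi$ is induced by a homomorphism $\widehat{E} \to \overline{\FF}_{2}$ for some $E$, and after shrinking $E$ we may assume that this homomorphism is injective.

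Comparing Chern roots, we find that $W$ and $W^{c}$ are isomorphic on $E$, for all $W$. So the conjugacy class in $Q$ of each $g \in E$ is stable under $C$. Its size is a power of $2$, so it contains an element fixed by $C$, and $g = 1$. Thus $E = 1$, as we wanted.

Therefore $M$ is finitely generated over $\overline{\FF}_{2}[x_{1}, \dots, x_{s}]$. By the Hilbert--Serre theorem, each inner sum in \eqref{eq:trace} is a polynomial in $t^{-1}$ divided by $\prod_{m}(1 - \epsilon_{m}t^{-d_{m}})$, where the $\epsilon_{m}$ are primitive $31$st roots of unity. The zeros of this product are roots of unity of order divisible by $31$.
\end{proof}

\section{The Jordan subgroup}

From now on $G$ is the complex group of type $E_{8}$, and $\fg$ is its Lie algebra. We use the following known facts \cite{Ad, Al, CG, CLSS, Gr2}.

\begin{itemize}
\item Every elementary abelian $2$-subgroup of $G$ has rank at most $9$.
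\item The elementary abelian subgroups of order $2^{5}$ whose involutions are all conjugate in $G$ form a single conjugacy class.
\item If $A$ is one of these subgroups, then $Q = C_{G}(A)$ has order $2^{15}$, its center and its commutator subgroup are equal to $A$, and $Q/A$ is elementary abelian. For $N = N_{G}(A)$ we have $N/Q = \GL(A)$.
\end{itemize}

Fix such a subgroup $A$, which is called a Jordan subgroup. Let $C \subseteq N$ be a subgroup of order $31$, and set $\Gamma = Q \rtimes C$. Set $V = Q/A$, and let $U$ be the character group of $A$; these are vector spaces over $\FF_{2}$ of dimensions $10$ and $5$. The commutator of $Q$, followed by $\chi \in U$, is an alternating form $\omega_{\chi}$ on $V$, which is non-zero if $\chi \neq 0$.

We write the product in the exterior algebra of $U$ by juxtaposition, and identify $\bigwedge^{5}U$ with $\FF_{2}$. Recall that a linear space of decomposable bivectors either has dimension at most $3$, or consists of multiples of a fixed vector. The group $Q$ has been studied in \cite{Gr1}; we derive what we need about it from the facts above.

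\begin{lemma}\label{lem:structure}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item The group $C$ fixes no non-trivial element of $Q$.
\item There is an isomorphism $V \simeq \bigwedge^{2}U$ under which $\omega_{\chi}(v, v') = vv'\chi$.
\item Every non-trivial $2$-subgroup of $N$ that is normalized by an element of order $31$ of $N$ contains $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $Q$ is finite, $\fg^{A} = 0$. The group $C$ permutes the $31$ weight spaces $\fg_{\chi}$ of $A$ simply transitively. So they have dimension $8$, and $\fg^{C}$ projects isomorphically onto each of them. The centralizer of $C$ in $G$ is connected, because $G$ is simply connected, and has dimension $8$, so it is a maximal torus. An element of $Q$ that lies in this torus acts trivially on $\fg^{C}$, hence on every $\fg_{\chi}$, so it is trivial.

(2) The irreducible $\GL(U)$-modules over $\FF_{2}$ of dimension at most $10$ are $\FF_{2}$, $U$, $\bigwedge^{2}U$ and their duals \cite{JLPW}. By (1), $V$ has no trivial composition factor. Fix $\chi \neq 0$, with stabilizer $P \simeq \FF_{2}^{4} \rtimes \GL_{4}(\FF_{2})$. As $\dim\fg_{\chi} = 8$, the form $\omega_{\chi}$ has rank at most $6$. The $P$-module $V/\operatorname{rad}\omega_{\chi}$ is self-dual, while the irreducible $P$-modules of dimension $4$ are not. So it has no composition factor of dimension $4$.

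If $V$ had two composition factors of dimension $5$, then every $\omega_{\chi}$ would have rank at most $2$. These forms would then have a common linear factor, hence a non-zero common radical, which is impossible because the center of $Q$ is $A$. So $V$ is $\bigwedge^{2}U$ or its dual, and $\operatorname{rad}\omega_{\chi}$ is a $P$-submodule of dimension $4$. Only $\bigwedge^{2}U$ has such a submodule. The quotient $\bigwedge^{2}(U/\chi)$ is absolutely irreducible, so it has only one non-zero invariant bilinear form.

(3) An element of order $31$ acts irreducibly on $A$, so it normalizes no non-trivial $2$-subgroup of $\GL(A)$. Hence our subgroup lies in $Q$, and either contains $A$ or meets it trivially. In the second case its image $L$ in $V$ is \emph{isotropic}, meaning that $vv' = 0$ for all $v, v' \in L$, and $\dim L \geq 5$ by (1).

A linear space of decomposable elements of $\bigwedge^{2}U$ has dimension at most $4$, so $L$ contains an element $v$ of rank $4$. Let $U' \subseteq U$ be the $4$-dimensional subspace with $v \in \bigwedge^{2}U'$. Then $v^{\perp} = \{v' \mid vv' = 0\}$ is a hyperplane in $\bigwedge^{2}U'$. It has dimension $5$, contains $L$ and is not isotropic, which is absurd.
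\end{proof}

Choose a basis $e_{1}, \dots, e_{5}$ of $U$, and set $e_{ab} = e_{a}e_{b} \in V$. The resulting basis of $\bigwedge^{3}V$ is indexed by the graphs with three edges on the vertices $1, \dots, 5$. Define $\tau \in \bigwedge^{3}V^{*}$ to have value $1$ on the thirty basis vectors
\[
e_{ia} \wedge e_{ib} \wedge e_{cd}, \qquad \{i, a, b, c, d\} = \{1, \dots, 5\},
\]
and value $0$ on all the others. Let $I \subseteq \bigwedge^{3}V^{*}$ be the span of the forms $y \wedge \omega_{\chi}$, with $y \in V^{*}$ and $\chi \in U$.

\begin{lemma}\label{lem:linear}
\leavevmode
\begin{enumerate}[\upshape(1)]
\item The form $\tau$ is not in $I$.
\item For each $v \in V$, the contraction $\iota_{v}\tau$ agrees on $v^{\perp}$ with some $\omega_{\chi}$.
\item The elements of $\bigwedge^{3}V^{*}/I$ that vanish on all isotropic subspaces form a space of dimension at most $5$.
\end{enumerate}
\end{lemma}

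\begin{proof}
The annihilator of $I$ is the kernel of the map $J\colon \bigwedge^{3}V \to V \otimes \bigwedge^{4}U$ given by
\[
J(v_{1} \wedge v_{2} \wedge v_{3}) = v_{1} \otimes v_{2}v_{3} + v_{2} \otimes v_{1}v_{3} + v_{3} \otimes v_{1}v_{2}.
\]
This map preserves the multidegree in $e_{1}, \dots, e_{5}$. Up to permuting the indices, there are four multidegrees.
\begin{itemize}
\item In multidegrees $(2,2,2,0,0)$ and $(3,1,1,1,0)$ there is a single basis vector, given by a triangle or a star, and it lies in $\ker J$.
\item In multidegree $(2,2,1,1,0)$, the kernel is spanned by $e_{12} \wedge (e_{13} \wedge e_{24} + e_{14} \wedge e_{23})$.
\item In multidegree $(2,1,1,1,1)$, the basis vectors $m_{ab} = e_{1a} \wedge e_{1b} \wedge e_{cd}$ correspond to the edges of the complete graph on $2, 3, 4, 5$, and $J$ is the boundary map of this graph. So the kernel is its space of cycles, of dimension $3$.
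\end{itemize}

(1) The cycle $m_{23} + m_{34} + m_{24}$ lies in $\ker J$, and $\tau$ takes the value $1$ on it.

(2) First we show that the restriction of $\tau$ to $\ker J$ is invariant under $\GL(U)$. For $\xi \in U^{*}$ define $\Theta_{\xi}\colon \bigwedge^{3}V \to \bigwedge^{4}U = U^{*}$ by
\[
\Theta_{\xi}(v_{1} \wedge v_{2} \wedge v_{3}) = (\iota_{\xi}v_{1})(\iota_{\xi}v_{2})v_{3} + (\iota_{\xi}v_{1})(\iota_{\xi}v_{3})v_{2} + (\iota_{\xi}v_{2})(\iota_{\xi}v_{3})v_{1}.
\]
Applying $\iota_{\eta}\iota_{\xi}$ to the equality $v_{1}v_{2}v_{3} = 0$, we obtain
\[
\Theta_{\xi + \eta} + \Theta_{\xi} + \Theta_{\eta} = (\iota_{\eta}\iota_{\xi} \otimes 1) \circ J.
\]
So for $w \in \ker J$ the map $\xi \mapsto \Theta_{\xi}(w)$ is an $\FF_{2}$-linear endomorphism of $U^{*}$. Its trace is $\sum_{i} e_{i}\,\Theta_{e_{i}^{*}}(w)$, and evaluating this expression on basis vectors shows that it equals $\tau(w)$. This proves the invariance.

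Statement (2) says that $\tau(v \wedge w) = 0$ whenever $w \in \bigwedge^{2}v^{\perp}$ is killed by all the $\omega_{\chi}$. Such an element $v \wedge w$ lies in $\ker J$, so we may assume that $v = e_{12}$ or $v = e_{12} + e_{34}$. In the first case $v^{\perp}$ is spanned by the edges that meet $\{1, 2\}$, so only connected graphs occur in $v \wedge w$. In the second case the index $5$ does not occur in $v \wedge w$. In both cases $\tau(v \wedge w) = 0$.

(3) Let $F \subseteq \ker J$ be the span of the lines $\bigwedge^{3}L$, for $L$ isotropic of dimension $3$. It contains the triangles and the stars. The subspace $L = \langle e_{12},\, e_{13} + e_{23},\, e_{14} + e_{24}\rangle$ then shows that $F$ contains the part of $\ker J$ of multidegree $(2,2,1,1,0)$, and so also its permutations.

Next, $L = \bigwedge^{2}\langle e_{1},\, e_{2} + e_{3},\, e_{4} + e_{5}\rangle$ shows that $F$ contains the cycle $m_{24} + m_{25} + m_{34} + m_{35}$. The cycles of length $4$ span a subspace of codimension $1$ in the space of cycles. Hence $F$ has codimension at most $5$ in $\ker J$.
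\end{proof}

\begin{proposition}\label{prop:unramified}
We have $1 \leq \ell\bigl(\Hnr(Q)\bigr) \leq 25$.
\end{proposition}

\begin{proof}
Let $q_{i} \in H^{2}(V, \FF_{2}) = \sym^{2}V^{*}$ be the class of the extension $Q/\ker e_{i}$. It is a quadratic form with polar form $\omega_{e_{i}}$. In the mod $2$ cohomology of a field containing $\CC$, classes of degree $1$ have square zero. So a $Q$-torsor over such a field defines a map from $\bigwedge^{*}V^{*}$ to its cohomology, and this map kills the $\omega_{\chi}$.

\emph{The class $\tau$ is unramified.} Consider a $Q$-torsor over $\kappa((x))$, where $\kappa \supseteq \CC$. It is given by a homomorphism $\widehat{\ZZ} \times \operatorname{Gal}(\kappa) \to Q$. If $v \in V$ is the image of $1 \in \widehat{\ZZ}$, then $\operatorname{Gal}(\kappa)$ maps to $v^{\perp}$, and the residue of $\tau$ is the image of $\iota_{v}\tau$ in $H^{2}(\kappa, \FF_{2})$. This is zero by Lemma~\ref{lem:linear}(2).

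\emph{An auxiliary group.} Identify $A$ with the $2$-torsion of $S = \mathbb{G}_{\mathrm{m}}^{5}$, so that the basic characters $\lambda_{1}, \dots, \lambda_{5}$ of $S$ restrict to $e_{1}, \dots, e_{5}$. Set $Q^{+} = (Q \times S)/A$, a central extension of $V$ by $S$. Let $X = W^{\circ}/Q^{+}$, where $W^{\circ}$ is an open subset of a representation on which $Q^{+}$ acts freely, with complement of large codimension. The map $W^{\circ}/Q \to X$ is a torsor under a split torus, so $\Hnr(Q) = \Hnr(\CC(X), \QQ/\ZZ)$.

The character group of $Q^{+}$ is $V^{*} \oplus \bigoplus_{i}\ZZ\mu_{i}$, where $\mu_{i}$ is trivial on $Q$ and equal to $2\lambda_{i}$ on $S$. The reduction of $c_{1}(\mu_{i})$ modulo $2$ is the inflation of $q_{i}$, because both classify the double cover $(Q \times S)/\ker e_{i}$ of $Q^{+}$.

Let $\beta$ be the integral Bockstein map. In the spectral sequence
\[
E_{2}^{a,b} = H^{a}\bigl(V, H^{b}(\cB S, \ZZ)\bigr) \Longrightarrow H^{a+b}(\cB Q^{+}, \ZZ)
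\]
we have $d_{3}\lambda_{i} = \beta q_{i}$. Since $E_{2}^{1,2} = 0$ and the odd rows vanish, the inflation $H^{4}(V, \ZZ) \to H^{4}(X, \ZZ)$ is injective.

The differential $d_{3}$ is injective on $E_{3}^{2,2}$. Indeed, let $x_{1}, \dots, x_{10}$ be coordinates on $V$, and let $y_{i} \in V^{*}$. The reduction modulo $2$ of $d_{3}(\sum_{i} \beta y_{i} \otimes \lambda_{i})$ is
\[
\sum_{i} y_{i}^{2}\,\Sq q_{i} = \sum_{m} x_{m}\Bigl(\sum_{i} y_{i}\,\frac{\partial q_{i}}{\partial x_{m}}\Bigr)^{2}.
\]
If this vanishes, then so does each bracket. This means that $v\,y(v) = 0$ for all $v \in V \otimes \overline{\FF}_{2}$, where $y(v) = \sum_{i} y_{i}(v)e_{i}$. For $v$ of rank $4$ this forces $y(v) = 0$, so all the $y_{i}$ are zero.

It follows that the torsion subgroup of $H^{4}(X, \ZZ)$ is $H^{4}(V, \ZZ)$. Equivalently, $H^{3}(X, \QQ/\ZZ) = H^{3}(V, \QQ/\ZZ)$. Moreover the $\beta q_{i}$ are linearly independent, so the kernel of $d_{3}$ on $E_{3}^{0,4} = \sym^{2}\widehat{S}$ is spanned by the $\lambda_{i}^{2}$ and the $2\lambda_{i}\lambda_{j}$.

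\emph{The upper bound.} The Bloch--Ogus spectral sequence \cite{BO} gives an exact sequence
\[
H^{3}(X, \QQ/\ZZ) \to H^{0}\bigl(X, \mathscr{H}^{3}(\QQ/\ZZ)\bigr) \to \CH^{2}(X) \otimes \QQ/\ZZ \to H^{4}(X, \ZZ) \otimes \QQ/\ZZ,
\]
whose second term contains $\Hnr(Q)$. By transfer, $\CH^{2}(X)$ and $H^{4}(X, \ZZ)$ modulo torsion are lattices in $\sym^{2}\widehat{S}$, and the kernel of the last map is their quotient. The first lattice contains $4\sym^{2}\widehat{S}$, and the second is contained in $\ker d_{3}$. So this quotient has length at most $5 \cdot 2 + 10 = 20$.

The group $H^{3}(V, \QQ/\ZZ)$ is killed by $2$, so the image of the first map is a quotient of $\bigwedge^{3}V^{*}/I$. Suppose that $\sigma \in \bigwedge^{3}V^{*}$ has unramified image, and let $L \subseteq V$ be isotropic of dimension $3$. The inverse image of $L$ in $Q^{+}$ is abelian, so $L$ lifts to a subgroup of $Q^{+}$. The field $\CC(W^{\circ}/L)$ is rational, so $\sigma$ vanishes in its cohomology, while the generator of $\bigwedge^{3}L^{*}$ does not. Hence $\sigma$ vanishes on $L$. By Lemma~\ref{lem:linear}(3) we get $\ell(\Hnr(Q)) \leq 20 + 5$.

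\emph{The class $\tau$ is not zero.} Suppose that $\tau$ vanishes in $H^{3}(\CC(X), \QQ/\ZZ)$, and lift it to a cubic polynomial $\widetilde\tau \in H^{3}(V, \FF_{2})$. Outside a closed subset of codimension $2$ of $X$, the class of $\widetilde\tau$ is the Gysin image of a class in $H^{1}(D, \QQ/\ZZ)$, for a smooth divisor $D$. The Bockstein of the latter is the Chern class of a line bundle on $D$. So $\beta\widetilde\tau \in H^{4}(X, \ZZ)$ is algebraic.

The group $\CH^{2}(X)$ is generated by Chern classes of representations \cite[\S 3]{To1}. We claim that in cohomology these are sums of products of Chern classes of characters. The non-zero forms $\omega_{\chi}$ have rank $6$. So an irreducible representation $W$ of $Q^{+}$ that is not a character has the form $\CC^{2} \otimes \CC^{2} \otimes \CC^{2}$, and the image of $Q^{+}$ is generated by the scalars and by three dihedral groups of order $8$, acting on the three factors.

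Let $\Pi$ be the image of $\GL_{2}^{3}$ in $\GL(W)$, and let $\delta$ be the character of $\Pi$ given by the product of the three determinants. In $H^{4}(\cB\Pi, \ZZ)$ we have
\[
c_{2}(W) = 7c_{1}(\delta)^{2} + \sum_{m=1}^{3} c_{2}\bigl(\mathfrak{sl}_{2}^{(m)}\bigr).
\]
Indeed, since $\Pi$ is connected this can be checked on a maximal torus, where $W$ has weights $s \pm u_{1} \pm u_{2} \pm u_{3}$ and both sides equal $28s^{2} - 4\sum_{m} u_{m}^{2}$. On $Q^{+}$ each $\mathfrak{sl}_{2}^{(m)}$ is a sum of characters, which proves the claim.

Since $\beta\widetilde\tau$ restricts to zero on $S$, no product $c_{1}(\mu_{i})c_{1}(\mu_{j})$ occurs in its expression. Hence
\[
\beta\widetilde\tau = \sum_{m} \beta y'_{m}\,\beta y''_{m} + \sum_{i} \beta y_{i}\,c_{1}(\mu_{i}) = \beta\Bigl(\sum_{m} y'_{m}(y''_{m})^{2} + \sum_{i} y_{i}q_{i}\Bigr)
\]
for some $y'_{m}, y''_{m}, y_{i} \in V^{*}$. By the injectivity of inflation, the two outer terms are already equal in $H^{4}(V, \ZZ)$. A cubic polynomial killed by $\Sq$ lies in the image of $\Sq$, so it maps to zero in $\bigwedge^{3}V^{*}$. Thus $\tau = \sum_{i} y_{i} \wedge \omega_{e_{i}}$, contradicting Lemma~\ref{lem:linear}(1).
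\end{proof}

\section{The computation}

We keep the notation $G \supseteq N \supseteq \Gamma \supseteq Q \supseteq A$ of the previous section.

\begin{theorem}\label{thm:main}
For every $G$-variety $Y$ we have
\[
z([Y/G]) \equiv \tfrac{1}{5}\,z([Y/\Gamma]) \pmod{\cO}.
\]
Furthermore, $z(\cB G)$ has a pole at a root of unity of order divisible by $31$.
\end{theorem}

The proof shrinks stabilizers by means of representations of dimension prime to $31$. The following lemma says when this is possible.

\begin{lemma}\label{lem:subgroups}
Let $K \subseteq G$ be a reductive subgroup with $K/K^{0}$ hypoelementary, and let $H \neq 1$ be a closed normal subgroup of $K$. Then either $K$ has a representation $W$ of dimension prime to $31$ with $W^{H} = 0$, or after conjugation we have $A \subseteq H \subseteq K \subseteq \Gamma$.
\end{lemma}

\begin{proof}
Assume that there is no such $W$.

First, no subgroup $B \neq 1$ of $H$ that is normal in $K$ is contained in a maximal torus $T$ of $G$. Suppose otherwise, and choose a root that is non-trivial on $B$. Let $\Omega$ be its orbit under the stabilizer of $B$ in the Weyl group, and set $W = \bigoplus_{\alpha \in \Omega}\fg_{\alpha}$. If $\alpha \in \Omega$, if $\gamma$ is a root that is trivial on $B$, and if $\alpha + \gamma$ is a root, then $\alpha + \gamma = s_{\gamma}(\alpha) \in \Omega$. So $W$ is stable under $C_{G}(B)^{0}$. It is also stable under $N_{G}(B) \cap N_{G}(T)$, and these two groups generate $N_{G}(B)$, by the conjugacy of maximal tori. Now $W^{B} = 0$, and $\dim W$ divides the order $2^{14}\,3^{5}\,5^{2}\,7$ of the Weyl group, contrary to our assumption.

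In particular $H^{0}$ is semisimple. Suppose that it is not trivial. Let $\mathfrak{s}_{1}, \dots, \mathfrak{s}_{r}$ be a $K$-orbit of simple ideals of its Lie algebra, each of dimension $d$; then $r \leq 8$. The representations $\bigoplus_{i}\mathfrak{s}_{i}$ and $\bigoplus_{i}\mathfrak{sl}(\mathfrak{s}_{i})$ of $K$ have no $H$-invariants, and one of their dimensions $rd$ and $r(d^{2} - 1)$ is prime to $31$. So $H$ is finite. Then $H \cap K^{0}$ is central in $K^{0}$, so it lies in a torus, and is therefore trivial.

Let $B \subseteq H$ be a minimal normal subgroup of $K$. It is not cyclic, since it does not lie in a torus, and it embeds in the hypoelementary group $K/K^{0}$. So $B$ is an elementary abelian $2$-group, on which $K$ acts irreducibly, through a cyclic group $D \subseteq \GL(B)$ of odd order.

Take a non-trivial weight $\chi$ of $B$ in $\fg$, and let $j$ be the largest power of $31$ dividing $n = \dim\fg_{\chi}$. As $j$ is odd, the representation $\bigoplus_{\psi \in D\chi}\bigwedge^{j}\fg_{\psi}$ of $K$ has no $B$-invariants. Its dimension is $|D\chi|\binom{n}{j}$, and $\binom{n}{j}$ is prime to $31$. So $31$ divides $|D|$.

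If $B$ has rank $m$, then $|D|$ divides $2^{m} - 1$, so $5$ divides $m$. Since $m \leq 9$, we get $m = 5$ and $|D| = 31$. Then $D$ permutes the involutions of $B$ transitively, so we may assume that $B = A$. Now $K \subseteq N$, and the image of $K$ in $N/Q$ is a Sylow $31$-subgroup. So a conjugate of $K$ under $N$ lies in $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:no-fixed}
Let a subgroup $K \subseteq \Gamma$ act on a variety $Y$. If no stabilizer contains $A$, then $z([Y/K]) \in \cO$.
\end{lemma}

\begin{proof}
We check the hypothesis of Proposition~\ref{prop:finite}(2) for a subgroup $H \neq 1$ of $K$ that does not contain $A$. It is clear if $|N_{K}(H)|$ is prime to $31$. Otherwise $H \cap Q = 1$ by Lemma~\ref{lem:structure}(3), so a faithful character of $\Gamma/Q$ is non-trivial on $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a $G$-variety $Y$, set
\[
\theta(Y) = z([Y/G]) - z([Y/N]) \in \QQ(t)/\cO.
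\]
We first show that $\theta(Y) = 0$. The function $\theta$ is additive, and passing to an equivariant vector bundle of rank $r$ multiplies it by $t^{r}$. Order algebraic groups by dimension, and then by number of components. We use induction on the largest stabilizer. By noetherian induction, we may replace $Y$ by any non-empty invariant open subset; in particular we may assume that $Y$ is irreducible.

\emph{Non-reductive stabilizers.} Suppose that for general $y \in Y$ the stabilizer $G_{y}$ is not reductive. After shrinking $Y$, the fixed spaces in $\fg$ of the unipotent radicals of the $G_{y}$ form a proper equivariant subbundle $F$ of the trivial bundle $\fg$. The fiber $F_{y}$ has no $G_{y}$-stable complement, because a complement would contain a non-zero vector fixed by the unipotent radical.

Let $E_{1} = \operatorname{Hom}(\fg/F, F)$, and let $E_{2} \subseteq \operatorname{Hom}(\fg/F, \fg)$ be the bundle of maps that induce a scalar on $\fg/F$. The fibers of $E_{1}$ and $E_{2}$ at $y$ have the same $G_{y}$-invariants, and after shrinking $Y$ these invariants form a subbundle $E_{0}$. The ranks of $E_{1}$ and $E_{2}$ differ by $1$. So for one of them, call it $E$, the number $\operatorname{rk}E - \operatorname{rk}E_{0}$ is prime to $31$. The variety $E \smallsetminus E_{0}$ has smaller stabilizers than $Y$, so
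\[
(t^{\operatorname{rk}E} - t^{\operatorname{rk}E_{0}})\,\theta(Y) = \theta(E \smallsetminus E_{0}) = 0.
\]
The factor on the left is a unit of $\cO$, so $\theta(Y) = 0$.

\emph{Reductive stabilizers.} By Richardson's theorem, the Levi subgroups of the stabilizers of general points are conjugate \cite{Ri}. So we may now assume that $Y = G \times^{M} Y_{0}$, where $M = N_{G}(H)$ for a reductive subgroup $H$, and all the points of $Y_{0}$ have stabilizer $H$. The group $M$ is reductive.

Apply Proposition~\ref{prop:conlon} to the $M/M^{0}$-torsors over $[Y/G]$ and $[Y/N]$ defined by $G \times^{M^{0}} Y_{0}$. This reduces us to the case $Y = G \times^{K} Y_{0}$, where $M^{0} \subseteq K \subseteq M$ and $K/K^{0}$ is hypoelementary. We replace $H$ by $H \cap K$.

If $H = 1$, then $[Y/G]$ and $[Y/N]$ are algebraic spaces, and $\theta(Y) = 0$. If there is a representation $W$ as in Lemma~\ref{lem:subgroups}, then by induction
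\[
(t^{\dim W} - 1)\,\theta(Y) = \theta\bigl(G \times^{K} (Y_{0} \times (W \smallsetminus 0))\bigr) = 0,
\]
so again $\theta(Y) = 0$.

We are left with the case $A \subseteq H \subseteq K \subseteq \Gamma$. Here
\[
[Y/G] = [Y_{0}/K] \quad\text{and}\quad [Y/N] = [(G/N \times Y_{0})/K],
\]
where $G/N$ is the variety of conjugates of $A$. By Lemma~\ref{lem:no-fixed}, modulo $\cO$ we may replace $G/N$ by the fixed locus of $A$. This locus is finite, because $\fg^{A} = 0$, and it consists of the conjugates $A'$ that are normalized by $A$.

The $K$-orbit of such an $A'$ contributes $z([Y_{0}/N_{K}(A')])$. By Proposition~\ref{prop:finite}, this lies in $\cO$ unless $N_{K}(A')$ contains an element of order $31$. Such an element normalizes the $2$-subgroup $A$ of $N_{G}(A')$, so Lemma~\ref{lem:structure}(3), applied to $A'$, gives $A' = A$. Hence $z([Y/N]) \equiv z([Y_{0}/K])$, which completes the proof that $\theta = 0$.

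\emph{From $N$ to $\Gamma$.} Apply Proposition~\ref{prop:conlon} to the $\GL(A)$-torsor $[Y/Q] \to [Y/N]$. The subgroup $C \subseteq \GL(A)$ is irreducible and is its own centralizer. So its conjugates are the only hypoelementary subgroups of order divisible by $31$. It has index $5$ in its normalizer, so \eqref{eq:marks} gives $a_{C} = 1/5$. The other terms lie in $\cO$ by Proposition~\ref{prop:finite}. Thus
\[
z([Y/G]) \equiv z([Y/N]) \equiv \tfrac{1}{5}\,z([Y/\Gamma]).
\]

Finally, let $Y$ be a point. By Lemma~\ref{lem:structure}(1) and Proposition~\ref{prop:unramified}, the group $\Gamma$ satisfies the hypotheses of Proposition~\ref{prop:frobenius}. Hence $z(\cB G) \notin \cO$.
\end{proof}

The following contains the theorem stated in the introduction.

\begin{corollary}\label{cor:main}
Let $k$ be a field of characteristic $0$, and let $G_{k}$ be a simple group of type $E_{8}$ over $k$. Then $\{G_{k}\}\{\cB G_{k}\} \neq 1$ in $\kcomp$, and hence in $\kstack$.
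\end{corollary}

\begin{proof}
Embed $G_{k}$ in $\GL_{n}$. If the equality held, the element
\[
\{G_{k}\}\{\GL_{n}/G_{k}\} - \{\GL_{n}\} \in \kvar[\LL^{-1}]
\]
would lie in every step of the filtration by dimension. For a given step, this is already true over a finitely generated subfield of $k$, which we can embed in $\CC$. So the corresponding element for the complex group $G$ also lies in every step, and $z$ vanishes on it. Since $\{G\}$ and $\{\GL_{n}\}$ are non-zero polynomials in $\LL$, we get $z(\cB G) = 0$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

The formula proposed by Behrend and Dhillon for the class of the stack of $G$-bundles on a curve \cite{BD} gives a rational function of $\LL$ when the curve is $\mathbb{P}^{1}$. For $E_{8}$ this cannot hold unless further relations are imposed on the ring.

\begin{corollary}
For $k = \CC$, the class of $\mathrm{Bun}_{G}(\mathbb{P}^{1})$ in $\kcomp$ is not a rational function of $\LL$.
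\end{corollary}

\begin{proof}
The stack has one stratum $\cB(L_{\lambda} \ltimes U_{\lambda})$ for each dominant cocharacter $\lambda$. Here $L_{\lambda}$ is the centralizer of $\lambda$, and $U_{\lambda}$ is unipotent of dimension $\langle 2\rho, \lambda\rangle + \frac{1}{2}\dim G/L_{\lambda}$. By \cite[Proposition~2.1]{TV} this stratum has class $\LL^{-\dim U_{\lambda}}\{\cB L_{\lambda}\}$.

Summing over the $\lambda$ with a given centralizer $L$ introduces denominators $\LL^{b} - 1$, where $b$ is a coefficient of $2\rho$ in the basis of simple roots. These coefficients are $92$, $136$, $182$, $270$, $220$, $168$, $114$ and $58$, all prime to $31$.

If $L \neq G$, its center has positive dimension, so $A$ has no fixed point on $G/L$. Then $z(\cB L) \in \cO$, by Theorem~\ref{thm:main} and Lemma~\ref{lem:no-fixed}. Hence $z(\mathrm{Bun}_{G}(\mathbb{P}^{1})) \equiv z(\cB G)$, which is not zero.
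\end{proof}

\begin{remark}
The argument does not compute $\{\cB E_{8}\}$, and it does not decide whether $\cB E_{8}$ is stably rational: a pole of $z$ gives infinitely many non-zero coefficients in the expansion at infinity, but the birationally invariant one, that of $t^{-2}$, is zero. It also leaves open the conjecture of \cite{PT} on spin groups, and the case of positive characteristic.
\end{remark}

\end{document}
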